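# Nonnegative Rank and Positive Semidefinite Rank Parameterized by the Size of the Factorization

Claude

*Autonomous unpublished manuscript*

## Abstract

The *nonnegative rank* of a matrix $M$ is the least $r$ such that $M$ is the product of two nonnegative matrices with inner dimension $r$. Arora, Ge, Kannan, and Moitra [STOC 2012] showed that, for fixed $r$, matrices of nonnegative rank at most $r$ can be recognized in polynomial time. They also showed that time $n^{o(r)}$ is impossible under the Exponential Time Hypothesis (ETH), where $n$ is the larger dimension of $M$. Moitra [SODA 2013] reduced the exponent of the algorithm to $O(r^2)$, leaving a quadratic gap. We close this gap by proving that, under the ETH, no algorithm runs in time $f(r)\cdot n^{o(r^2)}$. This holds even for matrices of rank $r$ with polynomially bounded integer entries. We then show that the optimal exponent for the *positive semidefinite rank* is $\Theta(r^4)$. Both reductions resemble the anchor construction that Galby, Khazaliya, Mc Inerney, Sharma, and Tale [MFCS 2022] designed for Metric Dimension.

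## 1 Introduction

Writing a nonnegative matrix as a short sum of nonnegative rank-one matrices is a basic task in data analysis, probability, and polyhedral combinatorics. Formally, given a nonnegative rational matrix $M$ and an integer $r$, the **Nonnegative Rank** problem asks for vectors $p_i,q_j\in\mathbb R^r_{\ge0}$ such that $M_{ij}=\langle p_i,q_j\rangle$ for all $i,j$. The **PSD Rank** problem asks the same question with real positive semidefinite (PSD) $r\times r$ matrices in place of the vectors. We call $r$ the *size* of the factorization.

Nonnegative factorizations became a standard tool in machine learning after the work of Lee and Seung [12]. Yannakakis [21] proved that they determine the size of the smallest linear extended formulation of a polytope. PSD factorizations play the same role for semidefinite formulations, and they also arise in quantum communication [6, 9]. See [8] and [5] for surveys of the two notions.

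Cohen and Rothblum [4] observed that Nonnegative Rank is decidable by quantifier elimination, and Vavasis [20] proved it NP-hard. Shitov showed that both problems are $\exists\mathbb R$-complete [16, 17]. Optimal nonnegative factorizations of rational matrices may need irrational entries [3].

In applications $r$ is usually small, which makes it the natural parameter. Arora, Ge, Kannan, and Moitra [1] gave an algorithm for Nonnegative Rank running in time $n^{O(r^22^r)}$, and in time $n^{O(r^2)}$ when $M$ has rank $r$. By a reduction from $d$-Sum, they also excluded time $n^{o(r)}$ under the ETH. Moitra [14] then obtained time $f(r)\cdot n^{O(r^2)}$ for all matrices. These bounds omit a factor polynomial in the bit length. To our knowledge, the gap between $r$ and $r^2$ has not been narrowed since.

PSD Rank is also polynomial for fixed $r$. This was shown by Gouveia, Robinson, and Thomas [10] for matrices of rank $\binom{r+1}2$, and by Shitov [18] in general. We know of no earlier lower bound on its exponent.

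| Problem | Upper bound | Earlier lower bound | This paper |
|---|---|---|---|
| Nonnegative Rank | $O(r^2)$ [14] | $\Omega(r)$ [1] | $\Omega(r^2)$ |
| PSD Rank | $O(r^4)$ (Section 4.4, following [18]) | none known to us | $\Omega(r^4)$ |

*Table 1: The exponent of $n$ in the running time. The lower bounds assume the ETH.*

**Our contributions.** We determine both exponents up to a constant factor (see Table 1). Section 3 shows that Moitra's exponent is optimal, and Section 4 treats PSD Rank. In both cases, the hard matrices have integer entries bounded by a fixed polynomial in $n$.

Our reductions resemble the proof by Galby et al. [7] that Metric Dimension is W[1]-hard parameterized by the feedback vertex set number plus pathwidth. They reduce from NAE-Integer-3-Sat [2] and encode an integer as a position on a cycle with two *anchor* vertices. The distances from this position to the two anchors have a constant sum, so the anchors read the integer in opposite directions. Clause gadgets meet the cycle only at the anchors, and the parameter essentially counts only the anchors. Clauses therefore cost nothing.

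We follow them in using integer clauses that cost nothing. In our setting, a column of one factor and a row of the other act as the two anchors. The new point is that anchors can be shared, so that $O(k)$ of them carry $k^2$ integers. The reduction in [1], by contrast, spends a constant number of dimensions on each integer.

We also borrow three other ideas. Viewing a factorization as a change of basis is standard [1, 10, 20]. Polygons are used to make a continuous choice discrete in [1], with a different gadget. Claim 3.1 is a variant of Marx's embedding of sparse graphs into blow-ups of line graphs of cliques [13].

## 2 Preliminaries

**Matrices.** We write $[t]=\{1,\dots,t\}$. The symbols $I$, $E$, $\mathbf 1$, and $e_i$ denote the identity matrix, the all-ones matrix, the all-ones vector, and the $i$-th unit vector. For a nonnegative vector $\beta$, we let $|\beta|$ be the sum of its entries. The Euclidean norm and the operator norm are both denoted by $\|\cdot\|$.

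The space $\mathbb S^p$ of real symmetric $p\times p$ matrices has the inner product $\langle A,B\rangle=\operatorname{tr}(AB)$, and $A\succeq0$ means that $A$ is PSD. We use two standard facts. If $A,B\succeq0$, then $\langle A,B\rangle\ge0$, with equality exactly when their ranges are orthogonal. If $\begin{pmatrix}A&Z\\Z^\top&B\end{pmatrix}\succeq0$, then the columns of $Z$ lie in the range of $A$.

**Factorizations.** The next observation applies to both kinds of factorization.

**Observation 2.1.** *Let $T$ be a nondegenerate bilinear form on a Euclidean space $\mathbb E$, and let $\mathcal A,\mathcal B$ be finite spanning subsets of $\mathbb E$. Suppose that $p_A,q_B\in\mathbb E$ satisfy $\langle p_A,q_B\rangle=T(A,B)$ for all $A\in\mathcal A$ and $B\in\mathcal B$. Then there are linear maps $U,W:\mathbb E\to\mathbb E$ with $p_A=U(A)$, $q_B=W(B)$, and $T(\cdot,\cdot)=\langle U(\cdot),W(\cdot)\rangle$.*

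*Proof.* The matrix $(T(A,B))_{A,B}$ has rank $\dim\mathbb E$, so the vectors $q_B$ span $\mathbb E$. If $\sum\alpha_AA=0$, then $\sum\alpha_Ap_A$ is orthogonal to every $q_B$, and hence is zero. Thus $A\mapsto p_A$ extends to a linear map $U$. The map $W$ is obtained symmetrically, and the last identity follows by bilinearity. ∎

**Complexity.** By the sparsification lemma [11] and Tovey's reduction [19], the ETH implies the following. For some $\varepsilon_0>0$, satisfiability cannot be decided in time $O(2^{\varepsilon_0m})$ for formulas with $m$ clauses, each having one to three literals, in which every variable occurs in at most three clauses. We call such formulas *sparse*.

We also use a theorem of Renegar [15]. Consider an existential sentence over the reals with $\nu$ variables and $s$ polynomials of degree at most $d$, whose coefficients have $L$ bits. It can be decided with $(sd)^{O(\nu)}L^{O(1)}$ bit operations and $(sd)^{O(\nu)}$ evaluations of its Boolean part.

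## 3 Nonnegative Rank

We reduce from the following problem, which we call **Grid-Integer-3-Sat**. An instance has $k^2$ variables $x_{ij}$, for $i,j\in[k]$, taking values in $[q]$, where $q\ge2$. A clause has the form $(y_1\ne a_1\vee\dots\vee y_h\ne a_h)$, where $1\le h\le3$ and $a_1,\dots,a_h\in[q]$. Here $y_1,\dots,y_h$ are distinct variables that all lie in one row, or all in one column, of the grid. The task is to satisfy all the clauses.

**Theorem 1.** *Unless the ETH fails, Nonnegative Rank has no algorithm running in time $f(r)\cdot n^{o(r^2)}$, for any function $f$. This holds even for integer matrices of rank $r$ with entries at most $n^{O(1)}$.*

Section 3.1 describes the reduction. Section 3.2 collects the claims needed to analyze it, and Section 3.3 completes the proof.

### 3.1 Reduction

We first turn the instance into a system of inequalities, which is reused in Section 4. Fix $t\ge3k$. The unknowns are two real $t\times t$ matrices $X$ and $Y$. For $Z\in\{X,Y\}$, we allow

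$$\text{column constraints }\ \sum_i\beta_iZ_{ij}\ge c\qquad\text{and}\qquad\text{row constraints }\ \sum_j\beta_jZ_{ij}\le c,$$

where $\beta\neq0$ is a nonnegative integer vector and $c\geq 0$ is an integer.

Let $\Pi$ be the set of points $(u,v)\in\mathbb R^2$ satisfying
$$u\ge1,\qquad qv\ge1,\qquad u+e(e+1)v\ge2e+1\quad\text{for all }e\in[q-1].$$

Name $3k$ of the rows $(\rho,1),(\rho,2),(\rho,3)$, for $\rho\in\mathbb Z_k$. A *slot* is a pair $\sigma=(\rho,j)$ with $\rho\in\mathbb Z_k$ and $j\in[2k]$. Let $u_\sigma,v_\sigma,w_\sigma$ be the entries of $X$ in column $j$ and in rows $(\rho,1),(\rho,2),(\rho,3)$, respectively. Let $u'_\sigma,v'_\sigma$ be the entries of $Y$ in column $j$ and in rows $(\rho,1),(\rho,2)$. We say that $\sigma$ *holds* $d\in[q]$ if
$$(u_\sigma,v_\sigma,w_\sigma)=(d,\,1/d,\,q+1-d)\qquad\text{and}\qquad(u'_\sigma,v'_\sigma)=(1/d,\,d).$$

The system $\Sigma_t$ consists of the following constraints.

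- **Bounds.** Every entry of $X$ and $Y$ is at least $0$ (a column constraint) and at most $q$ (a row constraint).
- **Slots.** For each slot $\sigma$, we add the column constraints expressing $(u_\sigma,v_\sigma)\in\Pi$, $(v'_\sigma,u'_\sigma)\in\Pi$, and $u_\sigma+w_\sigma\ge q+1$.
- **Variables.** The variable $x_{ij}$ owns the slots $\sigma=(i+j,\,j)$ and $\bar\sigma=(i+j,\,k+i)$, with $i+j$ taken modulo $k$. Every slot has exactly one owner. The two slots are meant to hold $x_{ij}$ and $q+1-x_{ij}$. We add the row constraints
$$u_\sigma+u_{\bar\sigma}\le q+1\qquad\text{and}\qquad w_\sigma+w_{\bar\sigma}\le q+1.$$
- **Clauses.** For a clause in a column of the grid, take the first slots of its variables. For a clause in a row, take the second slots and replace each $a_l$ by $q+1-a_l$. In both cases we get distinct slots $\sigma_1,\dots,\sigma_h$ in a single column of $X$. We add the column constraint
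$$\sum_{l=1}^h\Big(\frac{u_{\sigma_l}}{a_l}+a_lv_{\sigma_l}\Big)\ge2h+\frac1{q^2},\tag{1}$$
multiplied by $q^2a_1\cdots a_h$ to make it integral.
- **Products.** For each $i\in[t]$, we require $\sum_jX_{ij}Y_{ij}\le2k$. These are the only nonlinear constraints.

Put $\delta=1/(400\,tq^6)$. A *near-solution* of $\Sigma_t$ is a pair $(X,Y)$ that violates each constraint by at most $\delta$.

We now build the matrix. Let $t=3k$ and $r=3t$. Let $F$ be the $t\times t$ matrix with $2k$ on the diagonal and $tq^2$ elsewhere, and set
$$T=\begin{pmatrix}I&qE&F\\0&I&qE\\0&0&I\end{pmatrix}.$$
The sets $\mathcal A$ of row vectors and $\mathcal B$ of column vectors both contain all unit vectors of $\mathbb R^r$. Each linear constraint of $\Sigma_t$ contributes one more vector, written here in three blocks of length $t$.

| Constraint | Vector | Added to |
|---|---|---|
| $\sum_i\beta_iX_{ij}\ge c$ | $(\beta,\ -ce_j,\ cq\mathbf 1)$ | $\mathcal A$ |
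| $\sum_j\beta_jY_{ij}\le c$ | $(0,\ \beta,\ (c-q\lvert\beta\rvert)e_i)$ | $\mathcal A$ |
| $\sum_i\beta_iY_{ij}\ge c$ | $(cq\mathbf 1,\ -ce_j,\ \beta)$ | $\mathcal B$ |
| $\sum_j\beta_jX_{ij}\le c$ | $((c-q\lvert\beta\rvert)e_i,\ \beta,\ 0)$ | $\mathcal B$ |

We let $M=(aTb)_{a\in\mathcal A,\,b\in\mathcal B}$. If $M$ has a negative entry, we reject the instance, which is justified by Lemma 2 below. Otherwise we return $(M,r)$.

The matrix $M$ is integral and has rank $r=9k$. Its dimensions and entries are at most $(kq)^{O(1)}$. Since $n\ge\max\{k,q\}$, its entries are at most $n^{O(1)}$.

The intuition is as follows. A nonnegative factorization $T=UW$ must split each entry of the first block $qE$ into $X_{ij}$, stored in $U$, and $q-X_{ij}$, stored in $W$. So $X_{ij}$ has two anchors: a column of $U$ can push it up, and a row of $W$ can push it down. An extra row or column of $M$ imposes one inequality at one anchor without changing $r$. The polygon $\Pi$ lies above the hyperbola $uv=1$ and touches it only at the points $(d,1/d)$ with $d\in[q]$. The diagonal of $F$ forces all slots onto these points at once.

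### 3.2 Preliminary Claims

**Claim 3.1.** *Given a sparse formula with $m$ clauses and an integer $k$, one can compute, in time $(mkq)^{O(1)}$, an equivalent instance of Grid-Integer-3-Sat with $k^2$ variables and $q\le2^{9m/k^2+10}$.*

*Proof.* Split the clauses into $k$ groups of size at most $\lceil m/k\rceil$. Let $S_i$ be the set of Boolean variables occurring in group $i$. Put $s=\lceil9\lceil m/k\rceil/k\rceil$ and $q=2^s$.

We greedily assign a column in $[k]$ to each Boolean variable, so that no column receives more than $s$ variables of any $S_i$. When a variable is processed, each set $S_i$ containing it excludes fewer than $|S_i|/s\le k/3$ columns. There are at most three such sets, so some column is available.

Let the binary digits of $x_{ij}-1$ encode an assignment of the variables of $S_i$ that are in column $j$. In each column, forbid every pair of values of two grid variables that disagree on a common Boolean variable. Each clause of group $i$ depends on at most three grid variables of row $i$, and we forbid every combination of their values that falsifies it. All copies of a Boolean variable lie in one column, so the two instances are equivalent. ∎

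**Claim 3.2.** *For every $d\in[q]$, we have $(d,1/d)\in\Pi$. Every $(u,v)\in\Pi$ satisfies $uv\ge1$. If moreover $uv\le1+\theta$, then some $d\in[q]$ satisfies $|u-d|\le3q^2\theta$ and $v\le1/d+3q^2\theta$.*

*Proof.* The first statement follows from $d+e(e+1)/d-(2e+1)=(d-e)(d-e-1)/d\ge0$.

Let $(u,v)\in\Pi$. If $u\in[e,e+1]$ for some $e\in[q-1]$, let $d$ be the endpoint nearer to $u$. Then
$$uv-1\ge\frac{(u-e)(e+1-u)}{e(e+1)}\ge\frac{|u-d|}{2q^2}.$$
If $u>q$, let $d=q$. Then $uv-1\ge(u-d)/q$. In both cases $uv\ge1$, and $uv\le 1+\theta$ implies $|u-d|\le2q^2\theta$. Finally, since $u,d\ge1$, we get $v\le1/u+\theta\le1/d+|u-d|+\theta$. ∎

**Claim 3.3.** *For every $t\ge3k$, the following hold.*

*(i) If the Grid-Integer-3-Sat instance is satisfiable, then $\Sigma_t$ has a solution.*

*(ii) If $\Sigma_t$ has a near-solution, then the instance is satisfiable.*

*Proof.* For (i), let every slot hold its intended value, and set all other entries to zero. Each product sum is then $2k$ or $0$. Inequality (1) holds because $d/a+a/d=2+(d-a)^2/(ad)$, which is at least $2+1/q^2$ when $d\ne a$. The other constraints follow from Claim 3.2 and the definitions.

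For (ii), add $\delta$ to every entry of a near-solution. All column constraints now hold exactly, since their coefficient vectors are nonzero, nonnegative, and integral. In particular, all entries are nonnegative. The row constraints of the variables are violated by at most $3\delta$. The product constraints are violated by at most $\delta+2t\delta(q+\delta)+t\delta^2\le\zeta$, where $\zeta=6tq\delta$.

Fix $\rho$ and add the product constraints of rows $(\rho,1)$ and $(\rho,2)$. Summing over the $2k$ slots $\sigma=(\rho,j)$, we obtain
$$\sum_\sigma(u_\sigma u'_\sigma+v_\sigma v'_\sigma)\le4k+2\zeta.$$
By the AM–GM inequality and Claim 3.2, each summand is at least $2\sqrt{u_\sigma v_\sigma u'_\sigma v'_\sigma}\ge2\sqrt{u_\sigma v_\sigma}\ge2$. Hence each summand is at most $2+2\zeta$, and so $u_\sigma v_\sigma\le1+3\zeta$. Claim 3.2 gives $d_\sigma\in[q]$ with
$$|u_\sigma-d_\sigma|\le\xi\quad\text{and}\quad v_\sigma\le1/d_\sigma+\xi,\qquad\text{where }\xi=9q^2\zeta<\frac1{6q^3}.$$

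Consider the two slots $\sigma,\bar\sigma$ of a variable. Its first row constraint gives $u_\sigma+u_{\bar\sigma}\le q+1+3\delta$. Its second one, together with $u+w\ge q+1$ in both slots, gives $u_\sigma+u_{\bar\sigma}\ge q+1-3\delta$. Since $3\delta+2\xi<1$, it follows that $d_\sigma+d_{\bar\sigma}=q+1$. We assign the value $d_\sigma$ to this variable.

If a clause were falsified, then $d_{\sigma_l}=a_l$ for all $l$ in (1). The left-hand side of (1) would be at most $2h+6q\xi<2h+1/q^2$, a contradiction. ∎

The last claim is the usual fooling-set argument.

**Claim 3.4.** *Let $T=UW$, where $U$ and $W$ are nonnegative $r\times r$ matrices. After permuting and rescaling the columns of $U$, and correspondingly the rows of $W$, both matrices have unit diagonal and vanish wherever $T$ does.*

*Proof.* For each $x\in[r]$, choose $\pi(x)$ with $U_{x\pi(x)}W_{\pi(x)x}>0$. If $\pi(x)=\pi(y)$ for some $x>y$, then $T_{xy}>0$, which is false. So $\pi$ is a permutation, and we may assume that it is the identity.

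The inequalities $U_{xy}W_{yy}\le T_{xy}$ and $U_{xx}W_{xy}\le T_{xy}$ show that $U$ and $W$ vanish wherever $T$ does. Both are thus upper triangular, so $U_{xx}W_{xx}=1$, and we can rescale. ∎

### 3.3 Correctness of the reduction

**Lemma 1.** *If $M$ has a nonnegative factorization of size $r$, then $\Sigma_t$ has a solution.*

*Proof.* By Observation 2.1, there are $r\times r$ matrices with $UW=T$ such that $aU\ge0$ for all $a\in\mathcal A$ and $Wb\ge0$ for all $b\in\mathcal B$. As both sets contain the unit vectors, $U$ and $W$ are nonnegative. By Claim 3.4 and the equation $UW=T$, we may write
$$U=\begin{pmatrix}I&X&G\\0&I&qE-Y^\top\\0&0&I\end{pmatrix},\qquad W=\begin{pmatrix}I&qE-X&H\\0&I&Y^\top\\0&0&I\end{pmatrix},\tag{2}$$
where $G+XY^\top+H=F$. Since $G,H\ge0$, the diagonal of this equation gives the product constraints.

Now consider the four kinds of vectors, in the order of the table.

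- Entry $j$ of the second block of $aU$ is $\sum_i\beta_iX_{ij}-c$.
- Entry $i$ of the third block of $aU$ is $c-\sum_j\beta_jY_{ij}$.
- Entry $j$ of the second block of $Wb$ is $\sum_i\beta_iY_{ij}-c$.
- Entry $i$ of the first block of $Wb$ is $c-\sum_j\beta_jX_{ij}$.

These entries are nonnegative, so all linear constraints hold. ∎

**Lemma 2.** *If $\Sigma_t$ has a solution, then $M$ has a nonnegative factorization of size $r$.*

*Proof.* Define $U$ and $W$ by (2), with $G=F-XY^\top$ and $H=0$. The bounds and the product constraints make both matrices nonnegative, and $UW=T$. It remains to show that $aU\ge0$ for $a\in\mathcal A$ and $Wb\ge0$ for $b\in\mathcal B$.

The four entries listed in the proof of Lemma 1 are nonnegative because $(X,Y)$ is a solution. The only other negative contributions come from the blocks $-ce_j$. They equal $-c$ times an entry of $qE-Y^\top$ or of $qE-X$, and are offset by the block $cq\mathbf 1$. ∎

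*Proof of Theorem 1.* By Lemmas 1 and 2 and Claim 3.3, the reduction is correct. Suppose that some algorithm runs in time $f(r)\cdot n^{g(r)}$ with $g(r)=o(r^2)$. Fix $k$, and apply Claim 3.1 and our reduction to a sparse formula. This decides the formula in time
$$O\big(m^{O(1)}\cdot2^{C(g(9k)+1)m/k^2}\big),$$
where $C$ is an absolute constant. For a sufficiently large fixed $k$, this is $O(2^{\varepsilon_0m})$, contradicting the ETH. ∎

## 4 Positive Semidefinite Rank

A symmetric $p\times p$ matrix has $\binom p2$ independent off-diagonal entries. We show that each of them can serve as an anchor. The system $\Sigma_t$ then fits into a PSD factorization of size $O(\sqrt t)$.

**Theorem 2.** *PSD Rank can be solved in time $f(r)\cdot n^{O(r^4)}L^{O(1)}$ for a computable function $f$, where $L$ is the bit length of the input. Unless the ETH fails, it has no algorithm running in time $f(r)\cdot n^{o(r^4)}$, for any function $f$. This holds even for integer matrices of rank $\binom{r+1}2$ with entries at most $n^{O(1)}$.*

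### 4.1 Reduction

Let $p$ be the least integer with $\binom p2\ge3k$. Put
$$t=\binom p2,\qquad r=3p,\qquad\lambda=t^2q,\qquad\eta=\frac{\delta}{8p^2\lambda}.$$
Identify $[t]$ with the pairs of elements of $[p]$. For $i=\{a,b\}$ and $A\in\mathbb S^p$, let
$$v_i=e_a+e_b,\qquad P_i=v_iv_i^\top,\qquad S_i=e_ae_b^\top+e_be_a^\top,\qquad A[i]=A_{ab}.$$
Let $\mathcal V$ consist of the vectors $e_a$ and the vectors $e_a\pm e_b$ with $a<b$. The matrices $vv^\top$ with $v\in\mathcal V$ span $\mathbb S^p$. For $w\in\mathcal V$, let $N_w=\|w\|^2I-ww^\top$. This matrix is PSD, and $N_ww=0$.

Split $[r]$ into three consecutive *layers* of size $p$. For $A\in\mathbb S^r$, let $A_1,A_2,A_3$ be its diagonal blocks. For $A\in\mathbb S^p$, let $[A]_\ell\in\mathbb S^r$ have $A$ as its $\ell$-th diagonal block and zeros elsewhere. We write $A\oplus B\oplus C$ for a block-diagonal matrix.

A factorization will give rise to four linear maps $\Phi,\bar\Phi,\Psi,\bar\Psi:\mathbb S^p\to\mathbb S^p$. The first two represent $X$, and the last two represent $Y$. We control them through *tests*, which are triples $(A,w,c)$. A map $\Gamma$ *passes* such a test if $w^\top\Gamma(A)w\ge c\|w\|^2$. It *almost passes* if $w^\top\Gamma(A)w\ge(c-\eta)\|w\|^2$. We use the following tests.

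- For each constraint $\sum_i\beta_iX_{ij}\ge c$ of $\Sigma_t$, the test $(\sum_i\beta_iP_i,\ v_j,\ 2\lambda|\beta|+c)$ for $\Phi$.
- For each constraint $\sum_j\beta_jX_{ij}\le c$ of $\Sigma_t$, the test $(\sum_j\beta_jP_j,\ v_i,\ 2\lambda|\beta|-c)$ for $\bar\Phi$.
- For all $i\in[t]$ and $a\in[p]$, the *diagonal tests* $(P_i,e_a,2\lambda)$ for $\Phi$ and $(e_ae_a^\top,v_i,\lambda)$ for $\bar\Phi$.
- The same three families for $\Psi$ and $\bar\Psi$, with $Y$ in place of $X$.

Let $h$ be the maximum of $2k+2+ptq^2$ and of $2\lambda\operatorname{tr}A+|c|+1$ over all tests $(A,w,c)$. Put $\kappa=h+h^2/\eta$. We define bilinear forms $R$ on $\mathbb S^p$ and $T$ on $\mathbb S^r$ by
$$R(A,B)=(\lambda^2p+k+\eta+\kappa)\operatorname{tr}A\operatorname{tr}B-\kappa\langle A,B\rangle,$$
$$T(A,B)=\langle A,B\rangle+2\lambda\operatorname{tr}A_1\operatorname{tr}B_2+2\lambda\operatorname{tr}A_2\operatorname{tr}B_3+R(A_1,B_3).$$
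In a suitable orthonormal basis, $T$ is triangular with unit diagonal. It is therefore nondegenerate.

The sets $\mathcal A,\mathcal B\subseteq\mathbb S^r$ are as follows.

- Both contain $[vv^\top]_\ell$ for all $v\in\mathcal V$ and $\ell\in[3]$. In addition, $\mathcal B$ contains $[\mathbf 1\mathbf 1^\top]_\ell$ for all $\ell\in[3]$.
- Both contain $I+e_xe_y^\top+e_ye_x^\top$ for all $x,y\in[r]$ in different layers. Hence both span $\mathbb S^r$.
- Each test $(A,w,c)$ contributes one matrix according to the table below, where $\Delta=\kappa N_w-(c-\eta)I$ and $\mu=\lambda p(|c|+1)$.

| Test for | Matrix | Added to |
|---|---|---|
| $\Phi$ | $A\oplus\Delta\oplus\mu I$ | $\mathcal A$ |
| $\bar\Psi$ | $0\oplus A\oplus\Delta$ | $\mathcal A$ |
| $\Psi$ | $\mu I\oplus\Delta\oplus A$ | $\mathcal B$ |
| $\bar\Phi$ | $\Delta\oplus A\oplus0$ | $\mathcal B$ |

Let $M=(T(A,B))_{A\in\mathcal A,\,B\in\mathcal B}$. We reject if $M$ has a negative entry, which is justified by Lemma 4 below. Otherwise we return $(\eta^{-3}M,r)$. This matrix is integral and has rank $\binom{r+1}2$. Its dimensions and entries are at most $(kq)^{O(1)}$, and again $n\ge\max\{k,q\}$. Note that $r=\Theta(\sqrt k)$.

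The large multiple of $N_w$ in $\Delta$ makes a semidefinite inequality restrictive only in the direction $w$. It then acts as a single linear inequality, at the cost of the small error $\eta$. This is why Claim 3.3 allows near-solutions.

### 4.2 Preliminary Claims

**Claim 4.1.** *Let $w\in\mathcal V$ and $H\in\mathbb S^p$. If $\|H\|\le h$ and $w^\top Hw\ge\eta\|w\|^2$, then $H+\kappa N_w\succeq0$.*

*Proof.* Write a vector as $z=xw/\|w\|+y$ with $y\perp w$. Since $\|w\|\ge1$ and $\kappa-h=h^2/\eta$,
$$z^\top(H+\kappa N_w)z\ge\eta x^2-2h|x|\,\|y\|+(\kappa-h)\|y\|^2\ge0.\qquad∎$$

Suppose that $M$ has a PSD factorization of size $r$. By Observation 2.1, there are linear maps $U,W:\mathbb S^r\to\mathbb S^r$ with $T(A,B)=\langle U(A),W(B)\rangle$, such that $U$ is PSD on $\mathcal A$ and $W$ is PSD on $\mathcal B$. For an invertible matrix $g$, we may replace $U(\cdot)$ by $gU(\cdot)g^\top$ and $W(\cdot)$ by $g^{-\top}W(\cdot)g^{-1}$. We call this a *change of basis*. The next claim is the analog of Claim 3.4.

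**Claim 4.2.** *After a change of basis, the following hold for all $A\in\mathbb S^p$ and $\ell\in[3]$.*

*(i) $U([A]_\ell)$ is supported on the layers $\ge\ell$, and $W([A]_\ell)$ is supported on the layers $\le\ell$.*

*(ii) The $\ell$-th diagonal block of each of these two matrices is $A$.*

*(iii) Blocks $(1,2)$ and $(1,3)$ of $U([A]_1)$ are zero, and block $(2,3)$ of $W([A]_3)$ is zero.*

*Proof.* **(i)** Let $F_\ell$ be the sum of the ranges of the matrices $U([vv^\top]_m)$ with $v\in\mathcal V$ and $m\ge\ell$. Let $G_\ell$ be the sum of the ranges of the matrices $W([vv^\top]_m)$ with $v\in\mathcal V$ and $m\le\ell$. As $T([A]_m,[B]_{m'})=0$ for $m>m'$, we have $F_{\ell+1}\perp G_\ell$.

For $x,y\in[r]$, the value $T(e_xe_x^\top,e_ye_y^\top)$ is $1$ if $x=y$ and $0$ if $x>y$. Choose $f_x$ in the range of $U(e_xe_x^\top)$ and $g_x$ in the range of $W(e_xe_x^\top)$ with $\langle f_x,g_x\rangle\ne0$. The matrix $(\langle f_x,g_y\rangle)$ is triangular with nonzero diagonal, so both families are linearly independent. Hence $\dim F_{\ell+1}\ge(3-\ell)p$ and $\dim G_\ell\ge\ell p$, and these two spaces are orthogonal complements. After an orthogonal change of basis, $G_\ell$ is spanned by the first $\ell p$ unit vectors for each $\ell$. Item (i) follows by linearity.

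**(ii)** Fix $\ell$. Let $\varphi(A)$ and $\psi(A)$ be the $\ell$-th diagonal blocks of $U([A]_\ell)$ and $W([A]_\ell)$. By (i), we have $\langle\varphi(A),\psi(B)\rangle=\langle A,B\rangle$. We only make changes of basis inside layer $\ell$, and these preserve (i).

Let $D_a=e_ae_a^\top$ for $a\in[p]$. Choose $f_a$ and $g_a$ in the ranges of $\varphi(D_a)$ and $\psi(D_a)$ with $\langle f_a,g_a\rangle=1$. These vectors form dual bases. The range of $\varphi(D_a)$ is orthogonal to all $g_b$ with $b\ne a$, so it is spanned by $f_a$. Likewise, the range of $\psi(D_a)$ is spanned by $g_a$. Since $\langle\varphi(D_a),\psi(D_a)\rangle=1$, a change of basis gives $\varphi(D_a)=\psi(D_a)=D_a$ for all $a$. It follows that $\varphi$ and $\psi$ preserve diagonal entries.

For $i=\{a,b\}$, the PSD matrices $\varphi(P_i)$ and $\psi(P_i)$ are therefore $D_a+D_b+xS_i$ and $D_a+D_b+yS_i$, with $|x|,|y|\le1$. Their inner product is $2+2xy=\langle P_i,P_i\rangle=4$. So $x=y=\varepsilon_{ab}$ for some $\varepsilon_{ab}\in\{-1,1\}$, and $\varphi(S_i)=\psi(S_i)=\varepsilon_{ab}S_i$.

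The matrix $\psi(\mathbf 1\mathbf 1^\top)$ is PSD, with unit diagonal and off-diagonal entries $\varepsilon_{ab}$. It is thus the Gram matrix of pairwise parallel unit vectors. Hence $\varepsilon_{ab}=s_as_b$ for some signs $s_a$. The change of basis $\operatorname{diag}(s_1,\dots,s_p)$ makes $\varphi$ and $\psi$ the identity.

**(iii)** Let $Z(A)$ be the $p\times2p$ matrix formed by blocks $(1,2)$ and $(1,3)$ of $U([A]_1)$. For $v\in\mathcal V$, the matrix $U([vv^\top]_1)$ is PSD with first diagonal block $vv^\top$. So $Z(vv^\top)=vz_v^\top$ for some vector $z_v$. Apply $Z$ to the identity
$$(e_a+e_b)(e_a+e_b)^\top+(e_a-e_b)(e_a-e_b)^\top=2D_a+2D_b.$$
Adding rows $a$ and $b$ of the result gives $z_{e_a+e_b}=z_{e_a}+z_{e_b}$. Hence $Z(A)=AN$ for all $A$, where $N$ has rows $z_{e_a}^\top$. The change of basis $g=\begin{pmatrix}I&0\\-N^\top&I\end{pmatrix}$ makes $Z$ zero.

By the same argument, block $(3,2)$ of $W([A]_3)$ equals $AN'$ for a fixed matrix $N'$. It becomes zero under the change of basis for which $g^{-\top}$ is the identity plus the block $-N'^\top$ in position $(2,3)$. This second change mixes only layers 2 and 3, so $Z$ stays zero. In both changes, $g$ is block lower triangular with identity diagonal blocks, so (i) and (ii) are preserved. ∎

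### 4.3 Correctness of the reduction

**Lemma 3.** *If $M$ has a PSD factorization of size $r$, then $\Sigma_t$ has a near-solution.*

*Proof.* Take $U$ and $W$ as in Claim 4.2, and define
$$\Phi(A)=U([A]_1)_2,\quad\bar\Psi(A)=U([A]_2)_3,\quad\Psi(A)=W([A]_3)_2,\quad\bar\Phi(A)=W([A]_2)_1.$$

Consider a test $(A,w,c)$ for one of these maps, say $\Gamma$. The image of its matrix under $U$ or $W$ is PSD. By Claim 4.2(i) and (ii), this image has $\Gamma(A)+\Delta$ as a diagonal block. Since $N_ww=0$, the map $\Gamma$ almost passes the test.

We next expand $T([A]_1,[B]_2)$, $T([B]_2,[A]_3)$, and $T([P_i]_1,[P_i]_3)$ block by block. By Claim 4.2, only diagonal blocks contribute. The first two expansions give
$$\langle\Phi(A),B\rangle+\langle A,\bar\Phi(B)\rangle=2\lambda\operatorname{tr}A\operatorname{tr}B=\langle\Psi(A),B\rangle+\langle A,\bar\Psi(B)\rangle.\tag{3}$$
In the third, the contributions of layers 1 and 3 are inner products of PSD matrices. Therefore
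$$\langle\Phi(P_i),\Psi(P_i)\rangle\le R(P_i,P_i)=4(\lambda^2p+k+\eta).\tag{4}$$

Define $X$ and $Y$ by
$$v_j^\top\Phi(P_i)v_j=4\lambda+2X_{ij}\qquad\text{and}\qquad v_j^\top\Psi(P_i)v_j=4\lambda+2Y_{ij}.$$
By (3), we have $v_i^\top\bar\Phi(P_j)v_i=4\lambda-2X_{ij}$, and likewise for $\bar\Psi$ and $Y$. As all tests are almost passed, every linear constraint of $\Sigma_t$ holds up to $\eta\le\delta$.

The diagonal tests and (3) show that each diagonal entry of $\Phi(P_i)$ lies in $[2\lambda-\eta,\,2\lambda+2\eta]$. Hence $\Phi(P_i)$ is entrywise within $2\eta$ of $2\lambda I+\sum_jX_{ij}S_j$. In the same way, $\Psi(P_i)$ is entrywise within $2\eta$ of $2\lambda I+\sum_jY_{ij}S_j$. The entries of these two approximating matrices have absolute value at most $2\lambda$, so
$$\langle\Phi(P_i),\Psi(P_i)\rangle\ge4\lambda^2p+2\sum_jX_{ij}Y_{ij}-12p^2\lambda\eta.$$
Together with (4), this yields $\sum_jX_{ij}Y_{ij}\le2k+8p^2\lambda\eta=2k+\delta$. ∎

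**Lemma 4.** *If $\Sigma_t$ has a solution, then $M$ has a PSD factorization of size $r$.*

*Proof.* For $Z\in[0,q]^{t\times t}$ and $A\in\mathbb S^p$, let $L_Z(A)=\sum_{i,j}Z_{ij}A[i]S_j$. This matrix has zero diagonal, and the adjoint of $L_Z$ is $L_{Z^\top}$. If $A\succeq0$, then $|A[i]|\le\operatorname{tr}A$, and so $\|L_Z(A)\|\le\lambda\operatorname{tr}A$.

Given a solution $(X,Y)$, set
$$\Phi(A)=\lambda(\operatorname{tr}A)I+L_X(A),\qquad\bar\Phi(A)=\lambda(\operatorname{tr}A)I-L_{X^\top}(A),$$
and define $\Psi$ and $\bar\Psi$ in the same way from $Y$. These four maps satisfy (3). Each sends $I$ to $\lambda pI$, and sends every $A\succeq0$ to a PSD matrix of norm at most $2\lambda\operatorname{tr}A$. They pass all their tests, because $v_j^\top\Phi(P_i)v_j=4\lambda+2X_{ij}$ and $v_i^\top\bar\Phi(P_j)v_i=4\lambda-2X_{ij}$, and similarly for $Y$. The diagonal tests hold with equality.

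Define the linear map $\Theta$ by $\langle\Theta(A),B\rangle=R(A,B)-\langle\Phi(A),\Psi(B)\rangle$. For $v\in\mathcal V$,
$$\Theta(vv^\top)=H+\kappa N_v,\qquad\text{where }H=(k+\eta)\|v\|^2I-L_{Y^\top}(L_X(vv^\top)).$$
The entries of $L_{Y^\top}(L_X(vv^\top))$ have absolute value at most $tq^2$, so $\|H\|\le h$. If $v=e_a$, then $v^\top Hv=k+\eta$. If $v=e_a\pm e_b$ and $i=\{a,b\}$, then
$$v^\top Hv=4(k+\eta)-2\sum_jX_{ij}Y_{ij}\ge4\eta.$$
By Claim 4.1, $\Theta(vv^\top)\succeq0$ for every $v\in\mathcal V$.

Now let
$$U(A)=A+[\Phi(A_1)]_2+[\Theta(A_1)+\bar\Psi(A_2)]_3,\qquad W(B)=B+[\bar\Phi(B_2)]_1+[\Psi(B_3)]_2.$$
By (3) and the definition of $\Theta$, we have $\langle U(A),W(B)\rangle=T(A,B)$. It remains to check that $U$ is PSD on $\mathcal A$ and $W$ is PSD on $\mathcal B$.

Each member that does not come from a test is PSD, and so are all the terms added to it. For the terms involving $\Theta$, note that the argument is $0$, some $vv^\top$ with $v\in\mathcal V$, or $I=\sum_ae_ae_a^\top$.

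For a test $(A,w,c)$ for $\Phi$, we have
$$U(A\oplus\Delta\oplus\mu I)=A\oplus\big(\Phi(A)+\Delta\big)\oplus\big(\Theta(A)+\bar\Psi(\Delta)+\mu I\big).$$
The matrix $A$ is a nonnegative combination of matrices $vv^\top$ with $v\in\mathcal V$, so $A\succeq0$ and $\Theta(A)\succeq0$. The second block is PSD by Claim 4.1, applied to $\Phi(A)-(c-\eta)I$. The third is PSD because
$$\bar\Psi(\Delta)=\kappa\bar\Psi(N_w)-(c-\eta)\lambda pI\succeq-\mu I.$$
For the other three kinds of test, the images are
$$0\oplus A\oplus(\bar\Psi(A)+\Delta),\qquad(\bar\Phi(\Delta)+\mu I)\oplus(\Psi(A)+\Delta)\oplus A,\qquad(\bar\Phi(A)+\Delta)\oplus A\oplus0.$$
These are PSD for the same reasons. ∎

By Lemmas 3 and 4 and Claim 3.3, the reduction is correct. Since $r^4=\Theta(k^2)$, the lower bound of Theorem 2 follows exactly as in the proof of Theorem 1.

### 4.4 A matching algorithm

The upper bound follows the approach of Shitov [18], which combines a geometric description of the PSD rank [9] with Renegar's algorithm. We include a short argument to make the exponent explicit.

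Write $M_{ij}=\langle a_i,b_j\rangle$ with $a_i,b_j\in\mathbb Q^d$, where $d$ is the rank of $M$. If $d>\binom{r+1}2$, then the answer is No. Otherwise, $M$ has a PSD factorization of size $r$ if and only if there are subspaces $\mathcal L,\mathcal L'\subseteq\mathbb R^d\times\mathbb S^r$ with the following properties.

1. We have $\langle a,b\rangle=\langle A,B\rangle$ for all $(a,A)\in\mathcal L$ and $(b,B)\in\mathcal L'$.
2. For each $i$, there is $A_i\succeq0$ with $(a_i,A_i)\in\mathcal L$.
3. For each $j$, there is $B_j\succeq0$ with $(b_j,B_j)\in\mathcal L'$.

Indeed, such subspaces clearly yield a factorization. Conversely, given a factorization, take the spans of the pairs $(a_i,A_i)$ and $(b_j,B_j)$.

Spanning families of the two subspaces are described by $O(r^4)$ real variables, and property 1 consists of quadratic equations in them. Treat $a_i$ and $b_j$ as further free variables. Tarski's quantifier elimination then turns the conditions in properties 2 and 3 into quantifier-free formulas, in time depending only on $r$.

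After substituting the actual vectors, we obtain an existential sentence with $O(r^4)$ variables and at most $f_0(r)\cdot n$ polynomials of degree at most $f_0(r)$, for a computable function $f_0$. Renegar's algorithm decides it in time $f(r)\cdot n^{O(r^4)}L^{O(1)}$. This completes the proof of Theorem 2. ∎

## 5 Conclusion

We have shown that, under the ETH, the optimal exponents of Nonnegative Rank and PSD Rank are $\Theta(r^2)$ and $\Theta(r^4)$. In both cases, the exponent is the square of the dimension of the underlying cone, which is the number of parameters of a change of basis. The yes-instances of our reductions have rational factorizations. The lower bounds therefore also hold when the factors are required to be rational.

Several questions remain. Our hard matrices have the largest rank that a factorization of size $r$ permits. Does the exponent drop when the rank of $M$ is a fixed constant? We also do not know whether the same bounds hold for distinguishing factorization size $r$ from size $(1+\varepsilon)r$. Finally, it would be interesting to extend the anchor construction to Hermitian PSD factorizations and to the completely positive rank.
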